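\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tor}{\mathbb{T}^{2d}}
\newcommand{\hk}{\mathcal{H}_N(\kappa)}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\Op}{\mathrm{Op}_N}
\newcommand{\Sp}{\mathrm{Sp}(2d,\Z)}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Sharp bounds on scarring and entropy for\\ quantized toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every semiclassical measure of a quantized symplectic automorphism of the $2d$-torus has entropy at least half the topological entropy. This is the bound conjectured by Anantharaman, Koch and Nonnenmacher, in the setting of linear maps. It follows that, for every ergodic automorphism, the periodic orbits and all other zero entropy components together carry at most half of the mass. The constant $1/2$ is attained in each dimension. The proofs make no assumption of hyperbolicity, irreducibility or diagonalizability, and none on the values of Planck's constant.
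\end{abstract}

\section{Introduction}\label{sec:intro}

When the classical limit of a quantum system is ergodic, all but a vanishing proportion of its eigenfunctions spread uniformly over phase space. This is the Schnirelman theorem \cite{sc,z,cdv}, proven for maps of the torus in \cite{boudb}. The remaining eigenfunctions may converge to other invariant measures, and one would like to know how concentrated these can be. The extreme case is strong scarring, in which the limit gives positive mass to a periodic orbit.

For quantized toral automorphisms strong scarring does occur: Faure, Nonnenmacher and De Bi\`evre \cite{fndb} found eigenfunctions on the two-torus with half of their mass on a periodic orbit. In the opposite direction, Bonechi and De Bi\`evre \cite{bdb} considered an arbitrary ergodic automorphism in any dimension. They proved that if the pure point part of the limit is supported on finitely many orbits, its mass is at most $(\sqrt5-1)/2$. In this paper we obtain the optimal constant in the same generality, as a consequence of an optimal lower bound on the entropy.

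Let us state the results; definitions are recalled in Sections \ref{sec:quantum} and \ref{sec:classical}. Let $A\in\Sp$ act on $\tor=\R^{2d}/\Z^{2d}$. It is ergodic when none of its eigenvalues is a root of unity. A \emph{semiclassical measure} of $A$ is a limit of Wigner distributions of normalized eigenfunctions of its quantization $M(A)$. Such a measure is $A$-invariant. We write $\mu=\int\mu_x\,d\mu(x)$ for its ergodic decomposition and $h(\mu)$ for its Kolmogorov--Sinai entropy.

\begin{theorem}\label{thm:scars}
Let $A\in\Sp$ be ergodic and let $\mu$ be a semiclassical measure of $A$. Then
\[
\beta:=\mu\{x: h(\mu_x)=0\}\le \tfrac12 .
\]
In particular the pure point component of $\mu$, whatever its support, has mass at most $1/2$. If $\beta=1/2$, the other half of $\mu$ is a multiple of Lebesgue measure.
\end{theorem}

This follows from our main result, which needs some notation. A subspace $V\subset\R^{2d}$ is \emph{admissible} if it is $A$-invariant and spanned by integer vectors. Let $V^\perp$ be its symplectic complement and let $X_V=\R^{2d}/(V^\perp+\Z^{2d})$. This is the factor of $\tor$ whose characters have their frequencies in $V$. We denote by $\mu_V$ the image of $\mu$ on $X_V$ and set
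\[
H(V)=\sum_{\lambda\in\mathrm{sp}(A|_V)}\max(\log|\lambda|,0),\qquad H_A=H(\R^{2d}),
\]
counting multiplicities. Thus $H_A$ is the topological entropy of $A$.

\begin{theorem}\label{thm:entropy}
Let $A\in\Sp$ and let $\mu$ be a semiclassical measure of $A$. Then
\begin{equation}\label{eq:half}
h(\mu)\ge \tfrac12 H_A .
\end{equation}
More generally, for every admissible subspace $V$,
\begin{equation}\label{eq:relative}
h(\mu_V)-h(\mu_{V\cap V^\perp})\ge \tfrac12\bigl(H(V)-H(V\cap V^\perp)\bigr).
\end{equation}
\end{theorem}

Inequality (\ref{eq:half}) is the form taken on the torus by a conjecture of Anantharaman, Koch and Nonnenmacher \cite{akn}; see the introductions of \cite{ri} and \cite{kim}. The relative version (\ref{eq:relative}) controls scars on subtori as well as on points.

\begin{corollary}\label{cor:tori}
Let $A\in\Sp$ be ergodic and let $T$ be an admissible subspace which is not coisotropic, that is, $T^\perp\not\subset T$. If $\Sigma$ is a countable union of translates of the subtorus tangent to $T$, then $\mu(\Sigma)\le1/2$ for every semiclassical measure $\mu$.
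\end{corollary}

For irreducible matrices the proof also compares the weights of the ergodic components.

\begin{theorem}\label{thm:irred}
Let $A\in\Sp$ be ergodic, with characteristic polynomial irreducible over $\Q$. For every semiclassical measure $\mu$ and every $0\le a<H_A$,
\[
\mu\{x:h(\mu_x)\le a\}\le\mu\{x:h(\mu_x)\ge H_A-a\}.
\]
In particular the zero entropy components of $\mu$ weigh no more than its Lebesgue component.
\end{theorem}

The constant $1/2$ cannot be improved in any dimension, even for irreducible matrices.

\begin{theorem}\label{thm:sharp}
For each $d\ge1$ there is a hyperbolic $A\in\Sp$ with irreducible characteristic polynomial for which $\frac12(\delta_0+\mathrm{Leb})$ is a semiclassical measure.
\end{theorem}

We now compare these statements with earlier work. Two results are closest. The first sharpened \cite{bdb} for a restricted class of matrices, which contains all ergodic ones when $d=1$.

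\begin{theorem}[Faure and Nonnenmacher {\cite[Theorem 1.1 and \S5.3]{fn}}]
Let $A$ be ergodic with irreducible characteristic polynomial. Then the pure point component of a semiclassical measure weighs no more than its Lebesgue component.
\end{theorem}

Theorem \ref{thm:scars} extends the resulting bound $1/2$ to all ergodic matrices and from atoms to all zero entropy components. Theorem \ref{thm:sharp} answers the question, left open in \cite[\S5.3]{fn}, of whether $1/2$ is attained when $d>1$. For $d=1$, Theorem \ref{thm:irred} is due to Brooks \cite{br}. The second result belongs to the line of entropy bounds that begins with \cite{an,ann,akn}. To our knowledge it is the best such bound previously available on the torus.

\begin{theorem}[Rivi\`ere \cite{ri}]
Suppose $1$ is not an eigenvalue of $A$ and let $e^{\gamma_{\max}}$ be the spectral radius of $A$. Every semiclassical measure satisfies
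\[
h(\mu)\ge\sum_{\lambda\in\mathrm{sp}(A)}\max\Bigl(\log|\lambda|-\frac{\gamma_{\max}}2,\,0\Bigr).
\]
\end{theorem}

The right-hand side is strictly smaller than $H_A/2$ as soon as $A$ has two distinct positive Lyapunov exponents. For $A=B^2\oplus B\oplus\dots\oplus B$, with $B\in\mathrm{SL}(2,\Z)$ hyperbolic, it equals $H_A/(d+1)$.

Other recent results are of a different nature. Rivi\`ere and Wolf \cite{rw} obtain Lebesgue components for joint eigenfunctions of several commuting quantized automorphisms, whereas we assume no extra symmetry. Schwartz \cite{sch}, Dyatlov and J\'ez\'equel \cite{dj} and Kim \cite{kim} study the support of $\mu$, and prove that it is full under irreducibility assumptions. Kim also shows, for $A$ hyperbolic and diagonalizable, that $\mu$ cannot be \emph{supported} on finitely many of the subtori in Corollary \ref{cor:tori}. An example in \cite{kim} gives mass exactly $1/2$ to such a subtorus. The examples of Kelmer \cite{ke} show that coisotropic subtori must be excluded.

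The difficulty when $d>1$ is that each Lyapunov exponent has its own Ehrenfest time. At the shortest of these times, the uncertainty principle only sees the most unstable and the most stable directions. We recover the other directions by a classical argument. A long piece of an invariant leaf cannot return to a thin Bowen ball, because the norm of a nonzero algebraic integer is at least one. A measure of small \emph{total} entropy is therefore sparse along the fastest leaves. This is the mechanism behind the entropy inequality of Einsiedler and Lindenstrauss \cite{el1,el2}, and we prove the version we need in Section \ref{sec:classical}. The comparison of an eigenfunction with itself at the Ehrenfest time comes from \cite{bdb,fn}, and the idea of opposing components of low entropy comes from \cite{br}. Reducible matrices are handled by an optimization over admissible subspaces, modelled on the Harder--Narasimhan filtration.

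Section \ref{sec:quantum} recalls the quantization and Section \ref{sec:classical} contains the classical estimate. Theorem \ref{thm:entropy} is proven in Section \ref{sec:proof}, together with Theorems \ref{thm:scars} and \ref{thm:irred} and Corollary \ref{cor:tori}. Section \ref{sec:sharp} constructs the eigenfunctions of Theorem \ref{thm:sharp}.

\section{Quantum mechanics on the $2d$-torus}\label{sec:quantum}

We only list the facts that will be used, and refer to \cite{hb,boudb,bdb,dj} for the construction. Write $e(s)=e^{2\pi is}$ and let $\langle(q,p),(q',p')\rangle=q\cdot p'-q'\cdot p$ be the symplectic form. The characters of $\tor$ are $\chi_n(x)=e(\langle n,x\rangle)$, $n\in\Z^{2d}$.

For each integer $N=(2\pi\hbar)^{-1}$ and each Floquet parameter $\kappa$ there is a Hilbert space $\hk$ of dimension $N^d$. The Weyl quantizations $U_N(n)$ of the $\chi_n$ are unitary operators on $\hk$. They act irreducibly and satisfy
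\begin{equation}\label{eq:weyl}
U_N(n)U_N(m)=e\Bigl(-\frac{\langle n,m\rangle}{2N}\Bigr)U_N(n+m).
\end{equation}
For $f=\sum f_n\chi_n\in C^\infty(\tor)$ we put $\Op(f)=\sum f_nU_N(n)$.

We always take $N$ and $\kappa$ such that the metaplectic operator of $A$ preserves $\hk$. If $1$ is not an eigenvalue of $A$, such a $\kappa$ exists for every $N$. The restriction $M=M(A)$ is unitary and
\begin{equation}\label{eq:egorov}
M\,U_N(n)\,M^{-1}=U_N(An).
\end{equation}
A probability measure $\mu$ is a semiclassical measure of $A$ if there are normalized eigenfunctions $\psi_N$ of $M$, defined along some sequence $N\to\infty$, such that
\begin{equation}\label{eq:sc}
\langle\psi_N|\Op(f)\psi_N\rangle\to\mu(f)\qquad\text{for all } f\in C^\infty(\tor).
\end{equation}
By a diagonal argument, the set of semiclassical measures is weakly closed.

In Section \ref{sec:sharp} we use the space with $\kappa=0$. It is preserved whenever $A$ preserves $n_1\cdot n_2$ modulo $2$, where $n=(n_1,n_2)\in\Z^d\times\Z^d$. It can be identified with $\ell^2((\Z/N\Z)^d)$ in such a way that
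\begin{equation}\label{eq:model}
(U_N(n)\psi)(j)=e\Bigl(-\frac{n_1\cdot n_2}{2N}-\frac{n_2\cdot j}{N}\Bigr)\psi(j+n_1).
\end{equation}

\section{Invariant measures of toral automorphisms}\label{sec:classical}

The symplectic form plays no role in this section. Let $E$ be a Euclidean space, $\Lambda\subset E$ a lattice, $X=E/\Lambda$, and $\alpha$ a linear map with $\alpha\Lambda=\Lambda$. A subspace $Y\subset E$ is admissible if it is invariant and spanned by vectors of $\Lambda$. It is \emph{simple} if it is minimal among nonzero admissible subspaces; the characteristic polynomial of $\alpha|_Y$ is then irreducible. We write $X/Y$ for the torus $E/(Y+\Lambda)$ and define $H(Y)$ as before.

Since $|\det\alpha|_Y|=1$, the number $H(Y)$ is unchanged if $\alpha$ is replaced by $\alpha^{-1}$. In particular, dual spaces have the same $H$. By Kronecker's theorem, $H(Y)>0$ unless all eigenvalues of $\alpha|_Y$ are roots of unity.

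Let $\nu=\int\nu_x\,d\nu(x)$ be an invariant probability measure on $X$. For a finite partition $\cP$, let $\cP^m=\bigvee_{j=0}^m\alpha^{-j}\cP$ and let $\cP^m(x)$ be the atom containing $x$. We use the following standard facts \cite{wa,pa}.
\begin{itemize}
\item[(E1)] $h(\nu)=\int h(\nu_x)\,d\nu(x)$, and likewise for the images of $\nu$ and $\nu_x$ on any $X/Y$.
\item[(E2)] $-\frac1m\log\nu(\cP^m(x))\to h(\nu_x,\cP)$ for $\nu$-almost every $x$ (the Shannon--McMillan--Breiman theorem).
\item[(E3)] $h(\nu,\cP)\to h(\nu)$ when the diameter of $\cP$ tends to $0$.
\item[(E4)] $h(\nu)\le H(E)$. If $\alpha$ is ergodic, equality holds only for Lebesgue measure \cite{be}.
\item[(E5)] If $\bar\nu$ is the image of $\nu$ on $X/Y$, then $0\le h(\nu)-h(\bar\nu)\le H(Y)$. The upper bound is the relative variational principle \cite{lw}, the fibres being translates of a subtorus of entropy $H(Y)$.
\end{itemize}

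The first lemma is the arithmetic observation used in \cite{el1}.

\begin{lemma}\label{lem:norm}
Let $Y$ be simple and let $F\subset Y$ be a nonzero invariant subspace on which all eigenvalues have modulus less than $1$. There are $\delta,c>0$ with the following property. If $v\in F$, $m\ge0$ and $\mathrm{dist}(\alpha^jv,\Lambda)<\delta$ for $0\le j\le m$, then
\[
|v|<\delta\qquad\text{or}\qquad |v|\ge c\,e^{mH(Y)/\dim F}.
\]
\end{lemma}

\begin{proof}
Choose $\delta\le1$ so that nonzero vectors of $\Lambda$ have length at least $(\|\alpha\|+2)\delta$, and vectors of $\Lambda\setminus Y$ are at distance at least $\delta$ from $Y$. Write $v=n+\xi$ with $n\in\Lambda$ and $|\xi|<\delta$. Then $n$ and $\xi$ lie in $Y$. If $j<m$ and $|\alpha^j\xi|<\delta$, then $\alpha^{j+1}\xi$ is within $\delta$ of a lattice point of length less than $(\|\alpha\|+1)\delta$, which must be $0$. Hence $|\alpha^m\xi|<\delta$.

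If $n=0$ we are done, so assume $n\ne0$. Then $|n|\le2|v|$. The eigenvalues $\lambda$ of $\alpha|_Y$ are distinct; let $z_\lambda$ be the coordinates in an eigenbasis. As $Y$ is simple, the lattice vectors $n,\alpha n,\dots,\alpha^{\dim Y-1}n$ are independent, so their determinant in a basis of $Y\cap\Lambda$ is a nonzero integer. By Vandermonde's formula this determinant is a fixed multiple of $\prod_\lambda z_\lambda(n)$. Thus
\[
\prod_\lambda|z_\lambda(n)|\ge c_0>0 .
\]
For the $\dim F$ eigenvalues of $\alpha|_F$ we use $|z_\lambda(n)|\le C|v|$. For all the others $z_\lambda(v)=0$, so $|z_\lambda(n)|=|z_\lambda(\xi)|\le C\min(1,|\lambda|^{-m})$. The product is therefore at most $C|v|^{\dim F}e^{-mH(Y)}$, and the claim follows.
\end{proof}

We call a nonzero subspace $L\subset E$ \emph{split} if the following two conditions hold.
\begin{itemize}
\item The eigenvalues of $\alpha$ on $L$ are all inside, or all outside, the unit circle.
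\item $L=L_1\oplus\dots\oplus L_k$, where the $L_i$ are nonzero invariant subspaces of simple subspaces $Y_i$ whose sum is direct.
\end{itemize}
Then $H(Y_i)>0$. We put $\rho_i=\dim L_i/H(Y_i)$ and always number the $Y_i$ so that $\rho_1\ge\dots\ge\rho_k$. Let $Z_0=\{0\}$, $Z_i=Y_1\oplus\dots\oplus Y_i$ and $X_i=X/Z_i$. Writing $h_i(x)$ for the entropy of the image of $\nu_x$ on $X_i$, we define
\begin{equation}\label{eq:D}
D(x)=\sum_{i=1}^k\rho_i\bigl(h_{i-1}(x)-h_i(x)\bigr)\ge0 .
\end{equation}

A closed subset of a Euclidean space is \emph{$(R,K)$-sparse} if its intersection with each closed ball of radius $R$ can be covered by at most $K$ open unit balls. A closed set $S\subset X$ is $(R,K)$-sparse \emph{along $L$} if $\{v\in L:x+v\in S\}$ is $(R,K)$-sparse for every $x\in X$. Since $x$ is arbitrary, it suffices to test balls centred at $0$. The next proposition says that $D$ bounds the large scale dimension of $\nu$ along $L$.

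\begin{proposition}\label{prop:sparse}
Let $L$ be split, $a\ge0$ and $\epsilon>0$. For all large $R$ there is a smooth $f:X\to[0,1]$ such that $\nu(f)\ge\nu\{D\le a\}-\epsilon$ and $\mathrm{supp}\,f$ is $(R,R^{a+\epsilon})$-sparse along $L$.
\end{proposition}

\begin{proof}
Replacing $\alpha$ by $\alpha^{-1}$ does not change $D$. We may thus assume that $\|\alpha^j|_L\|\le C\theta^j$ for $j\ge0$, with $\theta<1$. Below, constants do not depend on $R$.

\smallskip\noindent\emph{Step 1: partitions.} Cut each $X_i$, $0\le i\le k$, into small parallelepipeds. Let $\cP_i$ be the join of the pullbacks to $X$ of the partitions of $X_i,\dots,X_k$. Then $\cP_{i-1}$ refines $\cP_i$, and $\cP_i$ is the pullback of a partition of $X_i$ of small diameter.

Let $\partial\subset X$ be the union of the boundaries of all atoms. Its $\eta$-neighbourhood has Lebesgue measure $O(\eta)$. By Fubini's theorem, after translating all the partitions by a suitable element of $X$ we have
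\[
\sum_{j\ge0}\nu\{x:\mathrm{dist}(x,\partial)\le\theta^j\}<\infty .
\]
In particular $\nu(\partial)=0$. By invariance and the Borel--Cantelli lemma,
\[
\tau(x):=\inf_{j\ge0}\theta^{-j}\,\mathrm{dist}(\alpha^jx,\partial)>0\qquad\nu\text{-a.e.}
\]
If $v\in L$ and $C|v|<\tau(x)$, then $x$ and $x+v$ lie in the same atom of $\cP_i^m$ for all $i$ and $m$.

Let $D_{\cP}(x)=\sum_i\rho_i\bigl(h(\nu_x,\cP_{i-1})-h(\nu_x,\cP_i)\bigr)$. By (E3), $D_\cP\to D$ almost everywhere along a sequence of such systems of partitions with diameters tending to $0$. Fix one for which
\[
\nu\{D_\cP>D+\epsilon/4\}<\epsilon/4 .
\]
We also require that, for each $i\ge1$, the atoms of $\cP_{i-1}$ have diameter in $X_{i-1}$ less than the number $\delta$ given by Lemma \ref{lem:norm} for the images of $L_i\subset Y_i$ in $E/Z_{i-1}$.

\smallskip\noindent\emph{Step 2: a weight with bounded integrals along $L$.} For $R\ge2$ put $m_i=\lceil\rho_i\log R\rceil$ and
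\[
w_i(x)=\frac{\nu(\cP_{i-1}^{m_i}(x))}{\nu(\cP_i^{m_i}(x))},\qquad w=w_1\cdots w_k,
\]
with $0/0=0$. We claim that
\begin{equation}\label{eq:weight}
\int_{v\in L,\ |v|\le R+1}w(x+v)\,dv\le C\qquad\text{for every }x\in X.
\end{equation}
The domain of integration lies in a product of balls $B_i\subset L_i$ of radius $CR$. Fix $i$ and any $x\in X$. The points $x+v$, $v\in B_i$, have the same image in $X_i$, so they lie in a single atom $\Delta$ of $\cP_i^{m_i}$.

Suppose that $x+v$ and $x+v'$ lie in the same atom $\Delta'\subset\Delta$ of $\cP_{i-1}^{m_i}$. Lemma \ref{lem:norm}, applied in $X_{i-1}$, shows that $|v-v'|\le C$ or $|v-v'|\ge c\,e^{m_i/\rho_i}\ge cR$. Now $B_i$ is covered by a bounded number of sets of diameter less than $cR$. Hence $\{v\in B_i:x+v\in\Delta'\}$ has volume at most $C$. If $\nu(\Delta)=0$ then $w_i$ vanishes on $\Delta$, and otherwise
\[
\int_{B_i}w_i(x+v)\,dv\le C\sum_{\Delta'\subset\Delta}\frac{\nu(\Delta')}{\nu(\Delta)}=C .
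\]
The function $w_i$ is invariant under translation by $Z_{i-1}$, so $w_i(x+v_1+\dots+v_k)$ does not depend on $v_1,\dots,v_{i-1}$. Integrating successively in $v_1\in B_1,\dots,v_k\in B_k$ gives (\ref{eq:weight}).

\smallskip\noindent\emph{Step 3: the sparse set.} By (E2), $-\log w/\log R\to D_\cP$ almost everywhere as $R\to\infty$. Choose $\tau_0>0$ with $\nu\{\tau<\tau_0\}<\epsilon/4$. For large $R$ there is then a compact set $S$, with $\nu(S)\ge\nu\{D\le a\}-\epsilon$, on which $w\ge R^{-a-\epsilon/2}$ and $\tau\ge\tau_0$. By Step 1 there is $\eta\in(0,1/2)$, independent of $R$, such that
\[
w(y+v)\ge R^{-a-\epsilon/2}\qquad\text{for }y\in S,\ v\in L,\ |v|\le\eta .
\]
Given $x\in X$, take a maximal $1$-separated subset of $\{v\in L:|v|\le R,\ x+v\in S\}$. The $\eta$-balls around its points are disjoint. By (\ref{eq:weight}) it has at most $CR^{a+\epsilon/2}$ points. So $S$ is $(R,K)$-sparse along $L$, with $K=R^{a+\epsilon}$, when $R$ is large.

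Some closed neighbourhood of $S$ has the same property. Otherwise there are points $x_j\to x$ such that none of the sets $\{|v|\le R:\mathrm{dist}(x_j+v,S)\le1/j\}$ can be covered by at most $K$ open unit balls. Let $\mathcal O$ be a union of at most $K$ open unit balls covering $\{|v|\le R:x+v\in S\}$, and pick $v_j\notin\mathcal O$ in the $j$-th set. A limit point $v$ of the $v_j$ satisfies $v\notin\mathcal O$, $|v|\le R$ and $x+v\in S$, a contradiction. It remains to take $f$ equal to $1$ on $S$ and supported in this neighbourhood.
\end{proof}

\section{Proof of Theorem \ref{thm:entropy}}\label{sec:proof}

We start with an uncertainty principle on $L^2(\R^r)$. It is a non-compact variant of the elementary volume bound discussed in \cite{dy}. For a bounded function $F$, let $F(Q)$ be multiplication by $F$. Let $F(P)$ be the Fourier multiplier by $F$, for the transform $\hat\varphi(p)=\int e(-p\cdot q)\varphi(q)\,dq$.

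\begin{lemma}\label{lem:up}
Let $R\ge1$. If $\Omega\subset\R^r$ is $(R,K)$-sparse and $\Omega'\subset\R^r$ is $(R,K')$-sparse, then
\[
\|\one_\Omega(Q)\,\one_{\Omega'}(RP)\|\le C_r\bigl(KK'R^{-r}\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix a Schwartz function $\phi\ge0$ such that $\phi\ge1$ on the ball of radius $\sqrt r$ and $\hat\phi$ is supported in the unit ball. Let $\Gamma$ be a maximal $1$-separated subset of $\Omega$ and put $F=\sum_{z\in\Gamma}\phi(\cdot-z)$. Then $\one_\Omega\le F\le C$ and $\hat F$ is supported in the unit ball. Each ball $B$ of radius $R$ contains at most $CK$ points of $\Gamma$, so
\[
\int_BF=\int\phi(y)\,\#\bigl(\Gamma\cap(B-y)\bigr)\,dy\le CK .
\]
Construct $F'$ from $\Omega'$ in the same way and let $G(p)=F'(Rp)$. It suffices to bound $\|F(Q)G(P)\|$.

Suppose a bounded operator $T$ enlarges supports by at most $2\ell$. Tile $\R^r$ by cubes $I$ of side $\ell$ and let $I^*$ be the $2\ell$-neighbourhood of $I$. Then $\|T\varphi\|^2=\sum_I\|\one_IT\one_{I^*}\varphi\|^2$ and the $I^*$ have bounded overlap, so
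\begin{equation}\label{eq:local}
\|T\|\le C\sup_I\|\one_IT\| .
\end{equation}
The operator $G(P)$ is a convolution with a distribution supported in the ball of radius $R$. Applying (\ref{eq:local}) with $\ell=R$ gives
\[
\|F(Q)G(P)\|\le C\sup_z\|F_z(Q)G(P)\|,\qquad F_z(q)=\phi\Bigl(\frac{q-z}R\Bigr)F(q).
\]
By the rapid decay of $\phi$, we have $\|F_z\|_2^2\le CK$. Moreover $\hat F_z$ is supported in the ball of radius $2$. We may therefore apply (\ref{eq:local}) on the Fourier side, with $\ell=1$, to the adjoint $G(P)F_z(Q)$. Bounding operator norms by Hilbert--Schmidt norms, we obtain
\[
\|G(P)F_z(Q)\|\le C\sup_I\|\one_IG\|_2\|F_z\|_2 ,
\]
where $I$ runs over unit cubes. Since $\|\one_IG\|_2^2\le CK'R^{-r}$, the lemma follows.
\end{proof}

From now on $\mu$ and $\psi_N$ are as in (\ref{eq:sc}). We pass to subsequences freely, since this does not change $\mu$. For admissible $V$ let $E_V=\R^{2d}/V^\perp$. The symplectic form identifies $E_V$ with the dual of $V$. The torus $X_V$ is the quotient of $E_V$ by the image of $\Z^{2d}$, and its characters are the $\chi_n$ with $n\in V\cap\Z^{2d}$.

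Consider two admissible subspaces $V,W$ such that
\begin{equation}\label{eq:interact}
H(V\cap W^\perp)<H(V).
\end{equation}
Let $\bar W\subset E_V$ be the image of $W$ and let $\bar V\subset E_W$ be the image of $V$. They are admissible, and the symplectic form puts them in duality. As $\bar V\simeq V/(V\cap W^\perp)$, we have $H(\bar W)=H(\bar V)>0$. We use the same letter for a vector and its image.

\begin{lemma}\label{lem:limit}
Along a subsequence, there are integers $t_N=O(\log N)$ and nonzero endomorphisms $J$ of $\bar W$ and $J'$ of $\bar V$ such that
\begin{equation}\label{eq:J}
\frac1N\langle n,A^{t_N}m\rangle\to\langle n,Jm\rangle=\langle J'n,m\rangle\qquad(n\in V,\ m\in W).
\end{equation}
The spaces $L=J\bar W\subset E_V$ and $L'=J'\bar V\subset E_W$ have the following properties.
\begin{itemize}
\item[(i)] They can be identified with $\R^r$, for some $r\ge1$, so that $p\cdot Jm=\langle p,m\rangle$ for $p\in L'$, $m\in W$, and so that $e^{-\gamma}A|_L$ and $e^{\gamma}A|_{L'}$ are orthogonal for some $\gamma>0$.
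\item[(ii)] They are split, with simple subspaces contained in $\bar W$ and $\bar V$ respectively.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e^\gamma>1$ be the spectral radius of $A$ on $\bar W$, and let $t_N$ be the least $t\ge0$ with $\|A^t|_{\bar W}\|\ge N$. Then $t_N\to\infty$ and
\[
e^{\gamma t_N}\le\|A^{t_N}|_{\bar W}\|\le CN .
\]
Along a subsequence, $N^{-1}A^{t_N}|_{\bar W}$ converges to some $J\ne0$. By duality $N^{-1}A^{-t_N}|_{\bar V}$ converges to some $J'$, and (\ref{eq:J}) holds. Both limits commute with $A$ and preserve every invariant subspace.

On the root space of an eigenvalue $\lambda$ of $A|_{\bar W}$, the Jordan form gives $\|(A-\lambda)A^t\|\le Ct^{-1}\|A^t\|$. Hence $(A-\lambda)J=0$ on this root space, and $J=0$ there if $|\lambda|<e^\gamma$. So $A|_L$ is diagonalizable over $\C$, with all eigenvalues of modulus $e^\gamma$. Choose an inner product on $L$ for which $e^{-\gamma}A$ is orthogonal.

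The formula $(J'n)\cdot(Jm)=\langle n,Jm\rangle=\langle J'n,m\rangle$ defines a nondegenerate $A$-invariant pairing between $L'$ and $L$. Taking an orthonormal basis of $L$ and the dual basis of $L'$ proves (i).

For (ii), use the primary rational canonical form to write $\bar W=\bigoplus_iW_i$. Here $W_i$ is admissible, $A$ is cyclic on $W_i$, and its minimal polynomial there is a power of an irreducible $\pi_i\in\Q[z]$. The subspace $Y_i=W_i\cap\ker\pi_i(A)$ is simple. We have $L=\bigoplus_i L_i$ with $L_i=JW_i\subset W_i$. Since $A|_L$ is diagonalizable, $L_i\subset Y_i$. Discarding the indices with $L_i=0$ shows that $L$ is split. The same argument applies to $L'$.
\end{proof}

Let $D$ be the function (\ref{eq:D}) associated with $(X_V,\mu_V,L)$, and let $D'$ be the one associated with $(X_W,\mu_W,L')$. The next proposition is the only place where quantum mechanics is used.

\begin{proposition}\label{prop:key}
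If $a,a'\ge0$ and $a+a'<r$, then
\begin{equation}\label{eq:key}
\mu_V\{D\le a\}+\mu_W\{D'\le a'\}\le1 .
\end{equation}
Consequently $\int D\,d\mu_V+\int D'\,d\mu_W\ge r$.
\end{proposition}

\begin{proof}
\emph{Step 1: the limiting algebra.} Let $\mathcal A$ be the universal $C^*$-algebra generated by unitary representations $n\mapsto\uu_n$ of $V\cap\Z^{2d}$ and $m\mapsto\vv_m$ of $W\cap\Z^{2d}$, subject to
\begin{equation}\label{eq:comm}
\uu_n\vv_m=e(-\langle n,Jm\rangle)\,\vv_m\uu_n .
\end{equation}
For $f\in C^\infty(X_V)$ and $g\in C^\infty(X_W)$ put $f(\uu)=\sum f_n\uu_n$ and $g(\vv)=\sum g_m\vv_m$. This is the functional calculus of commuting unitaries, so $0\le f\le1$ implies $0\le f(\uu)\le1$, and likewise for $g$.

Consider the $C^*$-algebra of bounded sequences of operators on the spaces $\hk$, modulo the sequences tending to $0$ in norm. In it, the classes of $(U_N(n))_N$ and $(U_N(A^{t_N}m))_N$ form two unitary representations. This follows from (\ref{eq:weyl}) and the fact that $A$ is symplectic. By (\ref{eq:weyl}) and (\ref{eq:J}) they satisfy (\ref{eq:comm}). They thus define a homomorphism from $\mathcal A$ to this algebra.

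Composing it with the limit of $\langle\psi_N|\cdot\,\psi_N\rangle$ along a free ultrafilter gives a state $\omega$ on $\mathcal A$. Since $\psi_N$ is an eigenfunction, (\ref{eq:egorov}) yields
\begin{equation}\label{eq:eigen}
\langle\psi_N|U_N(A^{t_N}m)\psi_N\rangle=\langle\psi_N|U_N(m)\psi_N\rangle .
\end{equation}
Hence
\begin{equation}\label{eq:marginals}
\omega(f(\uu))=\mu_V(f),\qquad\omega(g(\vv))=\mu_W(g).
\end{equation}

\smallskip\noindent\emph{Step 2: norms in $\mathcal A$.} We use the usual averaging argument for noncommutative tori. Define a representation $\pi$ of $\mathcal A$ on $L^2(L)=L^2(\R^r)$ by
\[
(\pi(\uu_n)\varphi)(q)=e(\langle n,q\rangle)\varphi(q),\qquad(\pi(\vv_m)\varphi)(q)=\varphi(q+Jm).
\]
These operators satisfy (\ref{eq:comm}). For $(x,y)\in X_V\times X_W$, let $\sigma_{x,y}$ be the automorphism of $\mathcal A$ that multiplies $\uu_n$ by $\chi_n(x)$ and $\vv_m$ by $\chi_m(y)$. For each $b\in\mathcal A$, the map $(x,y)\mapsto\sigma_{x,y}(b)$ is continuous and its average is a scalar. Indeed this is true of the elements $\uu_n\vv_m$, which span a dense subspace.

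Suppose that $\pi\sigma_{x,y}(b)=0$ for all $x,y$. Then the scalar $\iint\sigma_{x,y}(b^*b)\,dx\,dy$ is annihilated by $\pi$, so it is zero. By positivity and continuity, $b=0$. The direct sum of the representations $\pi\sigma_{x,y}$ is therefore injective, hence isometric.

By Lemma \ref{lem:limit}(i), $\pi(\vv_m)$ is the Fourier multiplier by $e(p\cdot Jm)=\chi_m(-p)$, $p\in L'$. We conclude that
\begin{equation}\label{eq:norm}
\|f(\uu)g(\vv)\|=\sup_{x,y}\|f(x+Q)\,g(y-P)\|_{L^2(\R^r)\to L^2(\R^r)} .
\end{equation}

\smallskip\noindent\emph{Step 3: the uncertainty principle.} Fix $\epsilon>0$ with $a+a'+2\epsilon<r$, and let $R=e^{\gamma j}$ with $j$ a large integer. Proposition \ref{prop:sparse} gives a function $f$ on $X_V$ for the data $(L,a,\epsilon)$, and a function $g_0$ on $X_W$ for $(L',a',\epsilon)$. Set $g=g_0\circ A^{-j}$. Then $\mu_W(g)=\mu_W(g_0)$ by invariance.

On $L'$ we have $A^{-j}=RO$ with $O$ orthogonal, so $g(y-p)=g_0(A^{-j}y-O(Rp))$. Thus, for all $x$ and $y$,
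\[
0\le f(x+q)\le\one_\Omega(q),\qquad0\le g(y-p)\le\one_{\Omega'}(Rp),
\]
where $\Omega$ is $(R,R^{a+\epsilon})$-sparse and $\Omega'$ is $(R,R^{a'+\epsilon})$-sparse. Lemma \ref{lem:up} and (\ref{eq:norm}) give
\[
\eta:=\|f(\uu)g(\vv)\|\le CR^{(a+a'+2\epsilon-r)/2}.
\]
Let $b=f(\uu)+g(\vv)$. As both terms lie between $0$ and $1$, we have $b^2\le b+2\eta$. Hence $\omega(b)^2\le\omega(b)+2\eta$, which implies $\omega(b)\le1+2\eta$. By (\ref{eq:marginals}),
\[
\mu_V\{D\le a\}+\mu_W\{D'\le a'\}-2\epsilon\le1+2\eta .
\]
Letting $j\to\infty$ and then $\epsilon\to0$ proves (\ref{eq:key}).

Finally, for $0<r'<r$, inequality (\ref{eq:key}) gives
\[
\int D\,d\mu_V+\int D'\,d\mu_W\ge\int_0^{r'}\bigl(\mu_V\{D>a\}+\mu_W\{D'>r'-a\}\bigr)da\ge r' .\qedhere
\]
\end{proof}

We now translate this into a statement about entropies. Fix an admissible subspace $V_*$, put $V_0=V_*\cap V_*^\perp$, and let $\mathcal L$ be the set of admissible $V$ with $V_0\subset V\subset V_*$. We say that $V\in\mathcal L$ has \emph{slope at most $s$} if
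\[
h(\mu_V)-h(\mu_{V'})\le s\bigl(H(V)-H(V')\bigr)
\]
for every $V'\in\mathcal L$ with $V'\subset V$ and $H(V')<H(V)$.

\begin{lemma}\label{lem:slope}
Suppose $V,W\in\mathcal L$ have slopes at most $s$ and $s'$ respectively, with $s+s'<1$. Then
\[
H(V)+H(W)\le H(V_*)+H(V_0).
\]
\end{lemma}

\begin{proof}
We first show that (\ref{eq:interact}) fails. Suppose it holds, and let $Y_i,Z_i,\rho_i$ be the data of the split space $L$. Let $V^{(i)}\subset V$ be the annihilator of $Z_i\subset E_V$, so that $V^{(0)}=V$. As $Z_i\subset\bar W$, we have $V^{(i)}\supset V\cap W^\perp\supset V_0$, so $V^{(i)}\in\mathcal L$. Moreover $X_V/Z_i=X_{V^{(i)}}$ and
\[
H(V)-H(V^{(i)})=H(Y_1)+\dots+H(Y_i),
\]
which is positive for $i\ge1$. Put $\rho_{k+1}=0$ and recall that $\rho_i\ge\rho_{i+1}$. Using (E1) and summing by parts twice,
\begin{align*}
\int D\,d\mu_V&=\sum_{i=1}^k(\rho_i-\rho_{i+1})\bigl(h(\mu_V)-h(\mu_{V^{(i)}})\bigr)\\
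&\le s\sum_{i=1}^k(\rho_i-\rho_{i+1})\bigl(H(Y_1)+\dots+H(Y_i)\bigr)=s\sum_{i=1}^k\rho_iH(Y_i)=sr .
\end{align*}
In the same way $\int D'\,d\mu_W\le s'r$. Since $s+s'<1$, this contradicts Proposition \ref{prop:key}.

Therefore $H(V)=H(V\cap W^\perp)\le H(V_*\cap W^\perp)$. The space $V_*/(V_*\cap W^\perp)$ is dual to $W/(W\cap V_*^\perp)=W/V_0$. So $H(V_*\cap W^\perp)=H(V_*)-H(W)+H(V_0)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
We prove (\ref{eq:relative}) for $V_*$; the case $V_*=\R^{2d}$ is (\ref{eq:half}). For $V\in\mathcal L$ put
\[
\tilde H(V)=H(V)-H(V_0),\qquad\tilde h(V)=h(\mu_V)-h(\mu_{V_0})\ge0,
\]
and define
\[
\Phi(s)=\sup_{V\in\mathcal L}\bigl(s\tilde H(V)-\tilde h(V)\bigr),\qquad0\le s\le1 .
\]
Then $\Phi(0)=0$. The function $\tilde H$ takes finitely many values. Grouping the subspaces according to this value shows that $\Phi$ is the maximum of finitely many affine functions with distinct slopes.

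Let $s\in(0,1)$ be a point where $\Phi$ is differentiable, and let $\eta>0$. There is $V\in\mathcal L$ with
\[
\tilde H(V)=\Phi'(s),\qquad s\tilde H(V)-\tilde h(V)\ge\Phi(s)-\eta .
\]
For every $V'\in\mathcal L$ it follows that $\tilde h(V)-\tilde h(V')\le s(\tilde H(V)-\tilde H(V'))+\eta$. As the positive differences of values of $\tilde H$ are bounded below, $V$ has slope at most $s+C\eta$.

Apply this at two points of differentiability $s,s'$ with $s+s'<1$, taking $\eta$ small. Lemma \ref{lem:slope} gives
\[
\Phi'(s)+\Phi'(s')\le\tilde H(V_*).
\]
Since $\Phi'$ is locally constant outside a finite set, this inequality also holds with $s'=1-s$, for all but finitely many $s$. Integrating over $s\in(0,1)$ yields $2\Phi(1)\le\tilde H(V_*)$. But $\Phi(1)\ge\tilde H(V_*)-\tilde h(V_*)$, so $\tilde h(V_*)\ge\frac12\tilde H(V_*)$.
\end{proof}

The eigenfunction equation was used only in (\ref{eq:eigen}), where an error $o(1)$ is harmless. As $t_N=O(\log N)$, the theorem therefore also holds for limits of normalized quasimodes satisfying $\|M\psi_N-z_N\psi_N\|=o(1/\log N)$ with $|z_N|=1$.

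\begin{proof}[Proof of Theorem \ref{thm:scars}]
Since $A$ is ergodic, $H_A>0$. By (\ref{eq:half}), (E1) and (E4),
\[
\tfrac12H_A\le\int h(\mu_x)\,d\mu(x)\le(1-\beta)H_A ,
\]
so $\beta\le1/2$. If $\beta=1/2$, almost every component of positive entropy has entropy $H_A$, and is Lebesgue measure by (E4). Finally, an atom of an invariant probability measure is a periodic point, whose ergodic component has zero entropy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
Let $V=T^\perp$ and $V_0=V\cap V^\perp$. By hypothesis $V_0\ne V$. Since $A$ is ergodic, Kronecker's theorem applied to $V/V_0$ gives $H_1:=H(V)-H(V_0)>0$. The image of $\Sigma$ in $X_V$ is countable, so the pure point part of $\mu_V$ has mass at least $\mu(\Sigma)$. This part has zero entropy. Applying (E5) to the continuous part and the map $X_V\to X_{V_0}$, we get
\[
h(\mu_V)-h(\mu_{V_0})\le(1-\mu(\Sigma))H_1 .
\]
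By (\ref{eq:relative}), the left-hand side is at least $H_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irred}]
Take $V=W=\R^{2d}$. The only simple subspace is $\R^{2d}$, so $k=1$ and $D(x)=D'(x)=r\,h(\mu_x)/H_A$. By (\ref{eq:key}),
\[
\mu\{h(\mu_x)\le a\}\le\mu\{h(\mu_x)>a'\}\qquad\text{for }0\le a'<H_A-a .
\]
Now let $a'$ increase to $H_A-a$. The last assertion is the case $a=0$, combined with (E4).
\end{proof}

\section{Constructing maximally scarred states}\label{sec:sharp}

We use short quantum periods, as in the two-dimensional construction of \cite{bdb0,fndb}. Theorem \ref{thm:scars} makes it unnecessary to compute the eigenfunctions: it suffices to put half of the mass at the origin.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Write $\R^{2d}=(\R^2)^d$, grouping each position with its conjugate momentum, and let
\[
B=\begin{pmatrix}2&1\\3&2\end{pmatrix},\qquad A(x_1,\dots,x_d)=(Bx_d,x_1,\dots,x_{d-1}).
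\]
Then $A$ is symplectic and $A^d=B\oplus\dots\oplus B$. With $\lambda=2+\sqrt3$, the characteristic polynomial of $A$ is $(z^d-\lambda)(z^d-\lambda^{-1})$, so $A$ is hyperbolic.

The number $\lambda$ is the fundamental unit of $\Q(\sqrt3)$. If $z^d-\lambda$ had a monic factor of degree $0<j<d$ over this field, its constant term would be a unit of modulus $\lambda^{j/d}$, which is impossible. Hence $\lambda^{1/d}$ has degree $2d$ over $\Q$, and the characteristic polynomial is irreducible. The matrix $A$ preserves $n_1\cdot n_2$ modulo $2$, so we may take $\kappa=0$.

Write $\lambda^k=a_k+b_k\sqrt3$ with integers $a_k,b_k$, and take $N=b_k$, which is comparable to $\lambda^k$. We have
\[
B^k-B^{-k}=2b_k\begin{pmatrix}0&1\\3&0\end{pmatrix},
\]
so $A^{2kd}\equiv\mathrm{Id}$ modulo $2N$. By (\ref{eq:model}), $U_N(n)$ depends only on $n$ modulo $2N$. Thus $M^{2kd}$ commutes with every $U_N(n)$, and is a scalar.

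Let $\varphi_N$ be the normalized tensor product of $d$ copies of the function $j\mapsto\max(0,1-|j|/\sqrt N)$, $|j|\le N/2$. From (\ref{eq:model}),
\[
\|U_N(n)\varphi_N-\varphi_N\|\le C\Bigl(\frac{|n|}{\sqrt N}+\frac{|n|^2}N\Bigr).
\]
Fix $\epsilon>0$. For $|t|\le(1-\epsilon)kd/2$ we have $\|A^t\|\le C\lambda^{|t|/d}\le CN^{(1-\epsilon)/2}$. For each fixed $n$, therefore,
\begin{equation}\label{eq:localized}
\|U_N(A^tn)\varphi_N-\varphi_N\|\to0\qquad\text{uniformly for }|t|\le(1-\epsilon)kd/2 .
\end{equation}

For a fixed integer $K\ge1$ define
\[
f_K=K^{-2d}\sum_{n\in\{0,\dots,K-1\}^{2d}}\chi_n,\qquad G=\Op(f_K)^*\Op(f_K),
\]
and average $G$ over one period:
\[
\bar G=\frac1{2kd}\sum_{t=-kd}^{kd-1}M^tGM^{-t}.
\]
The operator $\bar G$ is nonnegative and commutes with $M$. By (\ref{eq:egorov}) and (\ref{eq:localized}), $\langle\varphi_N|M^tGM^{-t}\varphi_N\rangle\to1$ uniformly for the times in (\ref{eq:localized}). These times make up a proportion $(1-\epsilon)/2+o(1)$ of the period, and the other terms are nonnegative. As $\epsilon$ is arbitrary, $\liminf_{k\to\infty}\|\bar G\|\ge1/2$.

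Choose a normalized eigenfunction $\psi_N$ of $M$ in the top eigenspace of $\bar G$. Then
\[
\langle\psi_N|G\psi_N\rangle=\langle\psi_N|\bar G\psi_N\rangle=\|\bar G\| .
\]
By (\ref{eq:weyl}), $\|G-\Op(|f_K|^2)\|\to0$. A subsequence of the $\psi_N$ therefore has a semiclassical measure $\mu^{(K)}$ with $\mu^{(K)}(|f_K|^2)\ge1/2$.

Let $\mu$ be a limit point of the $\mu^{(K)}$ as $K\to\infty$. It is again a semiclassical measure. We have $|f_K|\le1$, and $f_K\to0$ uniformly outside any neighbourhood of $0$. Hence every closed neighbourhood of $0$ has $\mu$-measure at least $1/2$, and so $\mu(\{0\})\ge1/2$. Theorem \ref{thm:scars} now forces $\mu=\frac12(\delta_0+\mathrm{Leb})$.
\end{proof}

In this example $A^d$ is reducible when $d>1$. We do not know whether strong scars can occur for $d>1$ when every power of $A$ has an irreducible characteristic polynomial.

\end{document}
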